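\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}

\title{Approximating the Achromatic Number: The Threshold is $n^{1/4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A proper coloring of a graph is complete if every two colors appear together on some edge. In the \textsc{Achromatic Number} problem, we seek a complete coloring with the largest possible number $\psi$ of colors. For graphs on $n$ vertices, the best published approximation ratio is $O(n\log\log n/\log n)$, due to Kortsarz and Krauthgamer (2001). Chaudhary and Vishwanathan conjectured that ratio $O(\sqrt\psi)$, and hence $O(\sqrt n)$, is achievable.

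For every fixed $\varepsilon>0$, we give a randomized polynomial-time algorithm with ratio $n^{\varepsilon}\cdot\min\{n^{1/4},\psi^{1/3}\}$ on general graphs. A short reduction shows that ratio $n^{1/4-\varepsilon}$ is NP-hard, so the algorithm determines the approximation exponent of the problem. Its main ingredients are a method for covering independent sets by a few sparse vertex sets, and a method for finding an independent set that such a cover misses.
\end{abstract}

\section{Introduction}

A \emph{complete coloring} of a graph $G$ is a partition of its vertices into independent sets, every two of which are joined by an edge. The largest number of parts in such a partition is the \emph{achromatic number} $\psi(G)$. Complete colorings are exactly the proper colorings that cannot be improved by merging two color classes. Thus $\psi(G)$ describes the worst outcome of the merging heuristic for graph coloring.

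The parameter goes back to Harary, Hedetniemi and Prins~\cite{HHP} in 1967. Yannakakis and Gavril~\cite{YG} proved that computing it is NP-hard, and it remains so on cographs and interval graphs~\cite{Bod}, and on trees~\cite{CE}. The problem is fixed-parameter tractable in the number of colors~\cite{FHHM}, and Jana et al.~\cite{JSSU} recently gave an algorithm with an explicit parameter dependence.

The approximability of the problem is much less well understood. Chaudhary and Vishwanathan~\cite{CV} obtained the first sublinear ratio, $O(n/\sqrt{\log n})$, and conjectured that $O(\sqrt{\psi(G)})$ is possible. Kortsarz and Krauthgamer~\cite{KK} improved the ratio to $O(n\log\log n/\log n)$. To our knowledge, this is still the best published bound for general graphs. Better ratios are known for special classes: $O(n^{4/5})$ for bipartite graphs~\cite{KS}, $O(n^{1/3})$ for graphs of girth at least five~\cite{KK}, and constants for trees~\cite{CV,KL}.

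On the negative side, ratio $2-\varepsilon$ is NP-hard~\cite{KK}. Assuming that NP has no randomized quasi-polynomial algorithms, the lower bound was raised to $(\log n)^{1/4-\varepsilon}$ in~\cite{KS} and to $\Omega(\sqrt{\log n})$ by Halld\'orsson et al.~\cite{HKRS}. The latter paper also shows that $\Theta(\sqrt{\log n})$ is the right ratio when the color classes need not be independent. These works leave two questions open.

\begin{description}
\item[Question 1:] Can the achromatic number of a general graph be approximated within $n^{1-c}$ for some constant $c>0$?
\item[Question 2:] What is the best possible exponent of $n$ in the approximation ratio?
\end{description}

We answer the first question positively, and show that the answer to the second is $1/4$.

\subsection{Our Results, Methods and Overview}

Our main result is the following algorithm.

\begin{theorem}\label{thm:main}
For every fixed $\varepsilon>0$, there is a randomized algorithm that, given an $n$-vertex graph $G$, runs in expected polynomial time and outputs a complete coloring with at least
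\[
\frac{\psi(G)}{n^{\varepsilon}\cdot\min\{n^{1/4},\,\psi(G)^{1/3}\}}
\]
colors. In particular, \textsc{Achromatic Number} has an $n^{1/4+\varepsilon}$-approximation.
\end{theorem}

This also improves the ratios quoted above for bipartite graphs and for graphs of girth five. When $\psi(G)\ge n^{c}$ for a constant $c>0$, it is polynomially better than the ratio conjectured in~\cite{CV}. It gives no information when $\psi(G)=n^{o(1)}$.

We outline the proof, ignoring factors of $n^{\varepsilon}$. Let $K=\psi(G)$ and $\rho=n^{1/4}$. We want $K/\rho$ colors. Deleting a vertex spoils at most one class of an optimal coloring, so we can afford to delete about $\rho$ vertices for each class that we build.

A new class must have an edge to every old class. To arrange this, we keep a list of \emph{regions}, such that the remaining non-neighbors of each old class lie in one region. An independent set that \emph{escapes}, meaning that it lies in no region, is then adjacent to all old classes. Each region has a \emph{level}, and the levels add up to about the number of classes built. A region of level at most $\rho$ is independent. A region of higher level is sparse in a sense made precise below. A region of level $\ell$ contains at most about $\ell\rho$ optimal classes, so most optimal classes escape.

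The first difficulty is to find an escaping set, which is NP-hard for arbitrary regions. In our setting, at most $K/\rho^2$ regions contain edges. Since $K\le\rho^4$, there are fewer \emph{pairs} of such regions than optimal classes. We use this to show that, unless a simple search succeeds, many disjoint escaping sets lie in the majority of the same three regions. A linear program finds a fractional mixture of escaping sets there, and sparsity lets us round it.

The second difficulty is to turn escaping sets into classes whose non-neighbors are sparse. We collect many escaping sets and look at a cluster of them with few mutual adjacencies. If the vertices compatible with the cluster form a sparse graph, we have a new region. If they contain a small dense subgraph, we use it to create adjacencies inside the cluster. Otherwise they contain a low-degree induced subgraph with enough edges to join the whole cluster. This subgraph may be too large to delete. We therefore put prices on its vertices, allow later steps to take them, and distribute what is left at the very end.

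Several steps adapt known ideas. Clusters are found by the greedy process of Kleitman and Winston~\cite{KW}. Our search for dense subgraphs follows the degree and neighborhood heuristics of~\cite{FKP}. The prices work like the replacement rule for streaming matchings in~\cite{FKMSZ}. Random colorings of bounded-degree subgraphs were used for complete partitions in~\cite{HKRS}. Further credits appear where the ideas are used.

To see that the exponent in Theorem~\ref{thm:main} cannot be lowered unless $\mathrm{NP}=\mathrm{ZPP}$, we include a short reduction from \textsc{3-Sat}.

\begin{theorem}\label{thm:hard}
For every fixed $\varepsilon>0$, it is NP-hard to approximate the achromatic number within $n^{1/4-\varepsilon}$.
\end{theorem}

\section{Preliminaries}

\emph{Generic Notations.} We write $[n]=\{1,\dots,n\}$. Let $G=(V,E)$ be a simple graph on $n$ vertices, and let $N(v)$ be the neighborhood of $v$. For $S,T\subseteq V$, let $e(S)$ be the number of edges of $G[S]$, and let $e(S,T)$ be the number of ordered pairs $(u,v)\in S\times T$ with $uv\in E$. The sets $S$ and $T$ are \emph{adjacent} if $e(S,T)>0$. For a function $y$ on vertices, $y(S)=\sum_{v\in S}y(v)$.

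A \emph{complete family} is a family of nonempty independent sets that are pairwise disjoint and pairwise adjacent.

\begin{observation}\label{obs:extend}
A complete family of $k$ sets extends in polynomial time to a complete coloring with at least $k$ colors.
\end{observation}

\begin{proof}
Take the uncovered vertices one at a time. Add each to a set in which it has no neighbor, or start a new set if there is none.
\end{proof}

\emph{Probabilistic Tools.} We use the following Chernoff bounds. If $Y$ is a sum of independent variables with values in $[0,b]$ and $\mathbb E Y=\mu$, then
\[
\Pr[Y\le\mu/2]\le e^{-\mu/(8b)},\qquad \Pr[Y\ge2\mu]\le e^{-\mu/(3b)},\qquad \Pr[Y\ge t]\le2^{-t/b}\ \text{ for }t\ge6\mu .
\]
Every random experiment in our algorithm succeeds with probability at least $1/2$, and its success can be checked in polynomial time. We always repeat it until it succeeds.

\section{Approximation Algorithm for Achromatic Number}

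In this section we prove Theorem~\ref{thm:main}. Assume $\varepsilon<1$, and put $\gamma=\varepsilon/16$. Constants in asymptotic notation may depend on $\gamma$. We assume that $n$ is sufficiently large, since small instances can be solved exactly.

The algorithm tries every $K\in[n]$ as a guess for $\psi(G)$ and returns the best coloring found. Fix $K$. Let $\Lambda$ and $\rho$ be the least powers of two with $\Lambda\ge n^\gamma$ and $\rho\ge\min\{n^{1/4},K^{1/3}\}$. Put
\[
L=\lceil\log_2n\rceil,\qquad B=\rho\Lambda^6,\qquad k=\frac{K}{\rho\Lambda^{15}} .
\]
Every fixed power of $L$ is $o(\Lambda^{1/4})$. The choice of $\rho$ gives
\begin{equation}\label{eq:rho}
K\le\rho^4,\qquad\text{and}\qquad K\le\rho^3\ \text{ or }\ n\le K\rho .
\end{equation}
Our goal is a complete family of $2k/5$ sets whenever $\psi(G)\ge K$. We may assume $k\ge1$.

We begin with the objects that the algorithm maintains. A \emph{state} $(U,p)$ consists of a set $U\subseteq V$ of \emph{live} vertices and nonnegative \emph{prices} $p$ on $V$, with $p(v)\le1$ for all $v\in U$. To \emph{kill} a vertex is to remove it from $U$. The \emph{cost} of the state is $|V\setminus U|+p(V)$.

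A \emph{level} is a number $\ell\in\{1,\Lambda,\Lambda^2,\dots\}$ with $\ell\le\rho^3$. There are $O(1)$ levels. For a level $\ell>\rho$, put $q_\ell=\Lambda\ell/\rho$, which is an integer larger than $\Lambda$.

\begin{definition}
A set $Z\subseteq V$ is a \emph{region of level $\ell$} in the following cases. If $\ell\le\rho$, we require that $Z$ is independent, and call the region \emph{thin}. If $\ell>\rho$, we require the two properties below, and call the region \emph{thick}.
\begin{itemize}
\item[(R1)] For all $v\in Z$, $S\subseteq N(v)\cap Z$ and $T\subseteq Z$, we have $e(S,T)\le6q_\ell(|S|+|T|)$.
\item[(R2)] Every complete family of subsets of $Z$, each of price at most $1$, has at most $\ell\rho\Lambda^4$ members.
\end{itemize}
\end{definition}

Thin regions also satisfy (R2). A region stays a region if we pass to a subset or raise prices.

\begin{definition}
A set $W\subseteq V$ is a \emph{dense spot of level $\ell$} if $|W|\le5\ell\Lambda$ and $e(W)\ge\ell^2/2$. It is a \emph{reserve of level $\ell$} if $G[W]$ has maximum degree at most $\ell L^2$ and $e(W)\ge\ell^2\sqrt\Lambda$.
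\end{definition}

An \emph{item} is a nonempty independent set of at most $B$ vertices. An item \emph{touches} an edge if it contains a neighbor of one of the endpoints.

\begin{definition}
A \emph{block of level $\ell$} consists of $\ell$ disjoint items, called its \emph{cores}, and a reserve $W$ of level $\ell$, such that each core touches at most $e(W)/20$ edges of $G[W]$. Its \emph{charge} is the function
\[
\pi(v)=20\ell B\cdot\frac{|N(v)\cap W|}{e(W)}\quad\text{for }v\in W,\qquad \pi(v)=0\quad\text{otherwise}.
\]
A single item also counts as a block of level $1$, with $W=\emptyset$ and $\pi=0$.

A \emph{system} is a sequence of blocks, with levels $\ell_t$, reserves $W_t$ and charges $\pi_t$, such that:
\begin{itemize}
\item[(S1)] all cores are disjoint, and cores from different blocks are adjacent;
\item[(S2)] $\sum_{t<s}\pi_t(W_s)\le\ell_sB$ for every $s$;
\item[(S3)] $\sum_t\pi_t(v)\le1$ for every vertex $v$ of a core.
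\end{itemize}
A state \emph{supports} the system if no core vertex is live and $p\ge\sum_t\pi_t$ pointwise.
\end{definition}

Given a list of regions, a set \emph{escapes} if it is contained in none of them. The algorithm rests on the next three lemmas. The procedures in all of our lemmas run in expected polynomial time.

\begin{lemma}\label{lem:escape}
Suppose we are given a state of cost at most $K/10$ and a nonempty list of regions of total level at most $K/(\rho\Lambda^6)$. We can find an escaping independent set of at most $\rho\Lambda^2$ live vertices, or correctly conclude that $\psi(G)<K$.
\end{lemma}

\begin{lemma}\label{lem:refine}
Let $(U,p)$ be a state of cost at most $K/10$ that supports a system $\cS$. Let $P\le k\Lambda^8$ be a power of $\Lambda^4$, and let $\Lambda^5\le s\le\rho\Lambda^{11/2}$. Suppose we are given $P$ disjoint items in $U$, each of size at most $s$ and adjacent to all cores of $\cS$.

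We can find a state $(U',p')$ with $U'\subseteq U$ and $p'\ge p$, whose cost is larger by $O(PB)$, together with one of the following.
\begin{itemize}
\item[(i)] An extension of $\cS$ by blocks of total level at least $P/\Lambda^4$, supported by $(U',p')$. Every new core contains a given item.
\item[(ii)] Regions with respect to $p'$, of total level at most $P$, and $P/\Lambda^4$ disjoint items in $U$. Each of these items contains a given item and has size at most $sL^{O(1)}$, and its non-neighbors in $U'$ all lie in one of these regions.
\end{itemize}
If $P=1$, the outcome is (i).
\end{lemma}

\begin{lemma}\label{lem:harvest}
Given a system of total level $\lambda$, we can find a complete family of at least $2\lambda/5$ sets.
\end{lemma}

We first derive the theorem from these lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We maintain a state, a system of total level $\lambda$, and a list of regions. While $\lambda<k$, they satisfy the following invariants.
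\begin{itemize}
\item[(I1)] The state supports the system and has cost $O(\lambda\Lambda^8B)$.
\item[(I2)] The regions have total level at most $1+\lambda\Lambda^8$.
\item[(I3)] For every core, its live non-neighbors all lie in one region.
\end{itemize}
Initially all vertices are live with price $0$, the system is empty, and the only region is $\emptyset$, of level $1$.

Suppose $\lambda<k$. Since $k\Lambda^8B=K/\Lambda$, the state has cost $O(K/\Lambda)$. The regions have total level at most $2k\Lambda^8\le K/(\rho\Lambda^6)$. Let $P_1$ be the power of $\Lambda^4$ with $k\Lambda^4\le P_1<k\Lambda^8$.

Apply Lemma~\ref{lem:escape} $P_1$ times, temporarily killing each set found. This adds at most $P_1B\le K/\Lambda$ to the cost, so the lemma stays applicable. If it reports $\psi(G)<K$, we abandon this guess. Otherwise we obtain $P_1$ disjoint escaping items. By (I3), each is adjacent to all cores.

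Apply Lemma~\ref{lem:refine} to these items with $s=\rho\Lambda^5$. Whenever the $j$th call has outcome (ii), make another call on the $P_{j+1}=P_j/\Lambda^4$ items it returns. \emph{Every call starts from the same state $(U,p)$.} There are $O(1)$ calls, so all item sizes stay below $\rho\Lambda^5L^{O(1)}\le\rho\Lambda^{11/2}$. Some call, say the $j$th, has outcome (i). We accept its extension of the system. If $j=1$, then $\lambda$ is now at least $k$ and we stop.

If $j>1$, we also add the regions returned by call $j-1$ to our list. We combine the states returned by calls $j-1$ and $j$, by intersecting their live sets and taking the pointwise maximum of their prices. The value of $\lambda$ grows by at least $P_j/\Lambda^4=P_{j-1}/\Lambda^8$. The cost grows by $O(P_{j-1}B)$, and the total level of the regions grows by at most $P_{j-1}$. Thus (I1) and (I2) are preserved. Every new core contains an item returned by call $j-1$, which gives (I3).

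Each iteration increases the integer $\lambda$. Once $\lambda\ge k$, Lemma~\ref{lem:harvest} and Observation~\ref{obs:extend} give a complete coloring with at least $2k/5$ colors. For $K=\psi(G)$, the ratio is $O(\rho\Lambda^{15})\le n^{\varepsilon}\min\{n^{1/4},K^{1/3}\}$.
\end{proof}

The rest of this section is organized as follows. Section~\ref{sec:escape} proves Lemma~\ref{lem:escape}. Section~\ref{sec:test} gives a structural result, from which Section~\ref{sec:refine} derives Lemma~\ref{lem:refine}. Section~\ref{sec:harvest} proves Lemma~\ref{lem:harvest}.

\subsection{Finding an Escaping Set: Proof of Lemma~\ref{lem:escape}}\label{sec:escape}

Throughout this subsection we work in $G[U]$ and intersect every region with $U$. There are at most $n$ regions. Put $r=\rho\Lambda$.

We first show that few vertices of a thick region see much of a well-spread weight. This is a weighted counterpart of the bound on heavy vertices in $K_{i,j}$-free graphs used by Agrawal et al.~\cite{ALPSV}. As in that paper, it lets us combine members of a large disjoint family without creating edges.

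\begin{lemma}\label{lem:heavy}
Let $Z$ be a thick region of level $\ell$, and let $q=q_\ell$, $x\ge1$ and $\delta\ge1/(3L^2)$. Let $y:Z\to[0,1/(xq\Lambda)]$ satisfy $y(Z)\le x$. Then the set $H=\{v\in Z:y(N(v)\cap Z)\ge\delta\}$ has at most $24qx/\delta$ vertices.
\end{lemma}

\begin{proof}
Assume $H\ne\emptyset$. We have $\sum_{w\in Z}y(w)|N(w)\cap H|\ge\delta|H|$. Let $A$ be the set of vertices of $Z$ with at least $\delta|H|/(2x)$ neighbors in $H$. Vertices outside $A$ contribute at most $\delta|H|/2$ to the sum. Hence some $v\in H$ has $y(N(v)\cap A)\ge\delta/2$.

Form a random set $S$ by taking each $w\in N(v)\cap A$ with probability $xq\Lambda\,y(w)$. Its expected size is $\mu\ge xq\Lambda\delta/2$. Taking expectations in (R1) with $T=H$ gives
\[
\frac{\mu\delta}{2x}\,|H|\le6q\mu+6q|H| .
\]
Since $\mu\delta/(2x)\ge q\Lambda\delta^2/4\ge12q$, the last term is at most half of the left side. Therefore $|H|\le24qx/\delta$.
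\end{proof}

The \emph{majority} of three regions is the set of vertices lying in at least two of them. This set also appears in the criterion of Berge and Duchet for the Helly property~\cite{BD}.

\begin{lemma}\label{lem:round}
Let $Y$ be the majority of three thick regions of the same level $\ell$, and let $x\in[4r]$. Suppose $y:Y\to\mathbb R$ satisfies
\begin{equation}\label{eq:lp}
0\le y\le\frac1{xq_\ell\Lambda},\qquad y(Y)\le x,\qquad y(Y\setminus Z)\ge1\ \text{ for every region }Z .
\end{equation}
Then we can find an escaping independent set of size at most $\rho\Lambda^2$.
\end{lemma}

\begin{proof}
Extend $y$ by zero, and put $\delta=1/L^2$. Any two vertices of $Y$ share one of the three regions. So if $v\in Y$ has $y(N(v))\ge\delta$, then in one of these regions containing $v$, its neighbors have weight at least $\delta/3$. By Lemma~\ref{lem:heavy}, there are at most $216q_\ell x/\delta$ such vertices, of total weight at most $216L^2/\Lambda\le1/2$. Set their weights to zero. Now $y(N(v))<\delta$ for every $v$ in the support of $y$, and $y(Y\setminus Z)\ge1/2$ for every region $Z$.

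Perform $8xL$ independent draws. A draw gives $v$ with probability $y(v)/x$, and nothing with the remaining probability. Keep a drawn vertex if none of its neighbors was drawn earlier. The kept vertices form an independent set of size at most $32rL\le\rho\Lambda^2$.

Fix a region $Z$, and a function $0\le y'\le y$ of total weight $1/2$ supported outside $Z$. The $y'$-weight of the neighborhood of one draw is at most $\delta$. Its expectation is $\sum_wy'(w)y(N(w))/x\le\delta/(2x)$. By the Chernoff bound, these weights sum to less than $1/4$, except with probability $2^{-L^2/4}$. As long as their sum is below $1/4$, the next draw gives a kept vertex outside $Z$ with probability at least $1/(4x)$. Thus the kept set lies in $Z$ with probability at most $2^{-L^2/4}+e^{-2L}$. A union bound over the regions finishes the proof.
\end{proof}

\paragraph{Description of the Algorithm.}
Let $g$ be the number of levels, and put $f=g\lceil1+1/\gamma\rceil$. We run three tests and stop as soon as one succeeds.
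\begin{enumerate}
\item Look for an escaping independent set of size at most $4(f+g)$, by enumeration.
\item For every thin region $Z$ and vertex $u$, form the independent set $(Z\cup\{u\})\setminus N(u)$, as in the enumeration algorithm of~\cite{TIAS}. If it escapes, use greedy set cover to find an escaping subset, where a vertex covers the regions that miss it. This subset is within a factor $1+\ln n$ of the smallest one. Accept it if its size is at most $\rho\Lambda^2$.
\item For every three thick regions of the same level and every $x\in[4r]$, check whether the linear program~\eqref{eq:lp} is feasible. If so, apply Lemma~\ref{lem:round}.
\end{enumerate}
If all tests fail, we report $\psi(G)<K$. The next two lemmas justify this.

\begin{lemma}\label{lem:hit}
If all three tests fail, then some set $X$ of at most $K/10$ vertices meets every escaping independent set of size at most $r$.
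\end{lemma}

\begin{proof}
For a vertex set $F$ and a level $\ell$, let $\varphi_\ell(F)$ be the number of base-$\Lambda$ digits in the number of level-$\ell$ regions containing $F$. Here $0$ has no digits. Put $\varphi(F)=\sum_\ell\varphi_\ell(F)$. Then $0\le\varphi(F)\le f$, and no $\varphi_\ell(F)$ increases when $F$ grows.

For $0\le j\le f+1$, a \emph{$j$-pair} is a pair $(F,I)$, where $I$ is an escaping independent set and
\[
F\subseteq I,\qquad|F|\le2j,\qquad|I|\le r+j^2,\qquad\varphi(F)\le f-j .
\]
It is \emph{minimal} if $I\setminus\{u\}$ does not escape for any $u\in I\setminus F$. Every $j$-pair can be made minimal by shrinking $I$.

By downward induction, we construct sets $X_j$ that meet $I$ for every $j$-pair $(F,I)$. There are no $(f+1)$-pairs, so we take $X_{f+1}=\emptyset$. Given $X_{j+1}$, take a maximal family of minimal $j$-pairs whose sets $I$ are pairwise disjoint and avoid $X_{j+1}$. Let $X_j$ be the union of $X_{j+1}$ with these sets. It suffices to show that these sets have total size at most $K/(10(f+1))$, for then $X=X_0$ is as required. Suppose they do not. We will show that Test~3 succeeds.

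\emph{Many sets share two regions.} Let $(F,I)$ belong to the family. For each $u\in I\setminus F$, fix a \emph{private region} that contains $I\setminus\{u\}$. It misses $u$, so different vertices have different private regions. A private region is thick, since otherwise Test~2 would succeed, as $|I|\le2r$. Since Test~1 fails, $|I|>4(f+g)$. Hence at least $|I|/(2g)\ge2$ private regions of this pair have the same level.

By the pigeonhole principle, there are a power of two $t\le4r$ and a level $\ell>\rho$ with the following property. For $\Omega(K/(tL))$ members of the family, $t/2<|I|\le t$ and there are $\Omega(t^2)$ ordered pairs of distinct private regions of level $\ell$. Put $q=q_\ell$. By~\eqref{eq:rho}, the number of regions of level $\ell$ is at most
\[
\frac{K}{\rho\Lambda^6\ell}=\frac{K}{\rho^2\Lambda^5q}\le\frac{\sqrt K}{\Lambda^5q}.
\]
So some pair $(Z_a,Z_b)$ occurs for $D=\Omega(tq^2\Lambda^{10}/L)\ge tq\Lambda^3$ members $(F_i,I_i)$, $i\in[D]$. For each $i$, there are distinct $u_i,v_i\in I_i\setminus F_i$ with
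\[
I_i\setminus\{u_i\}\subseteq Z_a,\qquad I_i\setminus\{v_i\}\subseteq Z_b .
\]
In particular, $F_i\subseteq Z_a\cap Z_b$ and $I_i\subseteq Z_a\cup Z_b$.

\emph{Some $F_o$ is compatible with half of them.} Give weight $1/D$ to each vertex of $\bigcup_iI_i$. Apply Lemma~\ref{lem:heavy} to $Z_a$ and to $Z_b$, with $x=t$ and $\delta=1/L^2$. The two resulting sets have at most $48qtL^2<D$ vertices in total. As the sets $F_i$ are disjoint, some $F_o$ avoids both. Every vertex of $F_o$ then has at most $2D/L^2$ neighbors in $\bigcup_iI_i$. Since $|F_o|=O(1)$, the set $F_o\cup I_i$ is independent for at least $D/2$ indices $i$.

\emph{Many sets share a third region.} For such an index, put $F'=F_o\cup\{u_i,v_i\}$. The set $F_o\cup I_i$ avoids $X_{j+1}$, so $(F',F_o\cup I_i)$ is not a $(j+1)$-pair. It meets every requirement except possibly the bound on $\varphi$. Hence $\varphi(F')\ge f-j\ge\varphi(F_o)$, which forces $\varphi_\ell(F')=\varphi_\ell(F_o)$. This number is positive because $F_o\subseteq Z_a$. Thus more than a $1/\Lambda$ fraction of the level-$\ell$ regions containing $F_o$ also contain $u_i$ and $v_i$.

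By averaging, one region $Z_c$ of level $\ell$ contains $u_i$ and $v_i$ for all $i$ in a set $J$ with $|J|\ge D/(2\Lambda)\ge tq\Lambda$. For $i\in J$, the set $I_i$ lies in the majority of $Z_a,Z_b,Z_c$. These sets are disjoint, and each escapes. Therefore, giving weight $1/|J|$ to their vertices solves~\eqref{eq:lp} with $x=t$. So Test~3 succeeds, a contradiction.
\end{proof}

It remains to deal with large escaping sets. The link between small induced matchings and few maximal independent sets is classical~\cite{BY}. We need a count in terms of the number of regions.

\begin{lemma}\label{lem:large}
Suppose $K\le\rho^3$, and let $X$ be as in Lemma~\ref{lem:hit}. Then $G'=G[U\setminus X]$ has at most $K/\Lambda^{12}$ escaping maximal independent sets.
\end{lemma}

\begin{proof}
Intersect all regions with $V(G')$. There are $T\le K/(\rho\Lambda^6)$ regions, and at most $K/\rho^2\le\rho$ of them are thick. Every independent set of $G'$ of size at most $r$ lies in a region.

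Call an independent set $F$ of $G'$ \emph{admissible} if $|F|\le r/2$ and $F$ lies in no thick region. The list $\cZ(F)$ of regions containing $F$ is then nonempty and consists of thin regions. Put $\tau=1/(2\rho L)$. Order the admissible sets by increasing value of $\ln|\cZ(F)|+\tau|F|$, breaking ties in a fixed way.

Let $I$ be an escaping maximal independent set of $G'$. Choosing one vertex of $I$ outside each thick region gives an admissible set of size at most $\rho$. Let $F$ be the first admissible subset of $I$. Comparing their values gives $|F|\le\rho+(\ln n)/\tau\le r/2-1$. So $F\cup\{u\}$ is admissible for each $u\in I$. By the choice of $F$,
\begin{equation}\label{eq:stable}
\text{each }u\in I\text{ is missed by at most }\tau|\cZ(F)|\text{ members of }\cZ(F).
\end{equation}
This has two consequences. First, $|\cZ(F)|\ge1/\tau$, because $I$ escapes. Second, $F$ determines $I$. Indeed, the vertices lying in more than half of the members of $\cZ(F)$ form an independent set, since any two share a thin region. This set contains $I$, and so equals $I$.

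Fix $Z\in\cZ(F)$. By maximality, $I$ dominates $Z\setminus I$. Let $\{u_1,\dots,u_j\}\subseteq I$ be a minimal set that dominates $Z\setminus I$. Each $u_i$ has a neighbor $v_i\in Z\setminus I$ that is adjacent to no other $u_{i'}$. The edges $u_iv_i$ form an induced matching, and none of their endpoints has a neighbor in $F$.

We claim that $j\le L$. Otherwise, adding to $F$ one endpoint from each of $L+1$ such edges gives $2^{L+1}>T$ independent sets of size at most $r$. Each lies in a thin region, and no two lie in the same one. This is impossible.

By~\eqref{eq:stable}, at least half of the members $Z'$ of $\cZ(F)$ contain all of $u_1,\dots,u_j$. Such a $Z'$ avoids $Z\setminus I$, so $F\subseteq Z\cap Z'\subseteq I$. Then $F$ is the first admissible subset of $Z\cap Z'$, and the pair $(Z,Z')$ determines $I$. Every $I$ is determined in this way by at least $1/(2\tau^2)$ pairs. Hence the number of sets $I$ is at most $2\tau^2T^2\le K^2/(\rho^4\Lambda^{12})\le K/\Lambda^{12}$.
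\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:escape}]
Suppose that all tests fail and that $G$ has a complete family of $K$ sets. At most $K/10$ of these sets meet $V\setminus U$ or have price above $1$. At most $K/10$ meet the set $X$ from Lemma~\ref{lem:hit}. By (R2), at most $K/\Lambda^2$ of the others lie in regions. So more than $K/2$ of the sets lie in $U\setminus X$ and escape. Each has more than $r=\rho\Lambda$ vertices, and thus $n>K\rho$.

By~\eqref{eq:rho}, we have $K\le\rho^3$. Our sets are pairwise adjacent, so they extend to distinct escaping maximal independent sets of $G[U\setminus X]$. This contradicts Lemma~\ref{lem:large}.
\end{proof}

\subsection{A Structural Result: Dense Spots, Reserves and Regions}\label{sec:test}

The following trichotomy is the source of all our regions and reserves.

\begin{lemma}\label{lem:test}
Given a state with $p(V)\le\rho^4$, a set $Z\subseteq U$ and a level $\ell$, we can find one of the following:
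\begin{itemize}
\item[(a)] a dense spot of level $\ell$ in $Z$;
\item[(b)] a reserve of level $\ell$ in $Z$, of price at most $\ell B$;
\item[(c)] a set $X$ with $|X|\le\ell B$ such that $Z\setminus X$ is a region of level $\ell$.
\end{itemize}
\end{lemma}

We prepare the proof with two lemmas. Call a set $W$ \emph{rich} if $e(W\setminus X)\ge\ell^2\Lambda$ for every $X$ with $|X|\le2\ell\Lambda$.

\begin{lemma}\label{lem:rich}
Inside a given rich set we can find a dense spot or a reserve of level $\ell$.
\end{lemma}

\begin{proof}
Insert the vertices of the rich set one at a time. Greedily maintain an edge-maximal subgraph $H$ of maximum degree at most $\ell$ on the inserted vertices. Stop when $H$ has at least $\ell^2\Lambda$ edges. This must happen. Otherwise at most $2\ell\Lambda$ vertices end with degree $\ell$, and all edges avoiding them belong to $H$, contrary to richness.

At this point $H$ has at most $\ell^2\Lambda+\ell$ edges. Let $X$ be its set of vertices of degree $\ell$, and let $Y$ consist of the other inserted vertices. Then $|X|\le4\ell\Lambda$. All edges of $G[Y]$ belong to $H$, so $G[Y]$ has maximum degree less than $\ell$.

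If $\ell$ inserted vertices each have at least $\ell$ $G$-neighbors in $X$, then together with $X$ they form a dense spot. Otherwise, delete all such vertices from $X$ and $Y$. This removes at most $\ell^2$ edges of $H$, and every remaining vertex has fewer than $\ell$ neighbors in $X$. If $X$ or $Y$ spans at least $\ell^2\Lambda/4$ edges, it is a reserve.

In the remaining case, at least $\ell^2\Lambda/4$ edges of $H$ join $X$ to $Y$. For some power of two $D$, at least $\ell^2\Lambda/(4L)$ of these edges meet the set
\[
X'=\{v\in X:D\le|N(v)\cap Y|<2D\}.
\]
Form $Y'$ by keeping each vertex of $Y$ independently with probability $\min\{1,\ell/D\}$. For $v\in X'$, the expected number of neighbors in $Y'$ is at most $2\ell$, and at least the number of $H$-neighbors of $v$ in $Y$. Each vertex of $Y$ contributes at most $\ell$ to $e(X',Y')$. By the Chernoff bounds, with probability $1-o(1)$, the graph $G[X'\cup Y']$ has maximum degree at most $\ell L^2$ and at least $\ell^2\Lambda/(8L)$ edges. Then $X'\cup Y'$ is a reserve.
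\end{proof}

The second lemma is a standard degree-splitting argument; compare~\cite{Pyb}.

\begin{lemma}\label{lem:trim}
Let $q\ge\Lambda$ be an integer. In a graph of minimum degree at least $q$ on $\nu\le n$ vertices, we can find a nonempty subgraph $H$ with maximum degree at most $5q$ and at least $q|V(H)|/(24L)$ edges.
\end{lemma}

\begin{proof}
Draw arcs from each vertex to $q$ of its neighbors. For some power of two $D\le\nu$, the set $Y$ of vertices with in-degree in $[D,2D)$ receives at least $q\nu/L$ arcs. Each edge carries at most two arcs. If $D\le q$, the edges under the arcs into $Y$ give the required subgraph.

If $D>q$, note that $q\nu/(2DL)\le|Y|\le q\nu/D$. Select each vertex independently with probability $q/D$, and keep the arcs from selected vertices into $Y$. With probability $1-o(1)$, at most $2q\nu/D$ vertices are selected, and each vertex of $Y$ receives between $q/2$ and $4q$ kept arcs. The resulting graph has maximum degree at most $5q$, at least $q|Y|/4$ edges, and at most $3q\nu/D\le6L|Y|$ vertices.
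\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Put $M=\ell\rho\Lambda^4$, so that $M=o(\ell B)$. By Lemma~\ref{lem:rich}, it suffices to find a rich set of price $O(M)$, or to obtain a region by deleting $O(M)$ vertices.

Suppose $\ell\le\rho$, and take a maximal matching of $G[Z]$. If it has at least $3\ell^2\Lambda$ edges, the endpoints of that many edges form a rich set of price at most $M$. Otherwise, deleting all its endpoints leaves an independent set. From now on assume $\ell>\rho$, and put $\Delta=\rho^2$ and $h=\ell\Lambda^2$.

\emph{Step 1: bounding degrees.} For each $d\in\{1,2,4,\dots,\Delta\}$, run the following process on $Z$, starting with no arcs. A vertex is \emph{full} if it has $h$ incoming arcs. Repeatedly choose a new \emph{center}, that is, a vertex of price at most $d/\Delta$ with at least $d$ neighbors in $Z$ that are not full. Draw arcs from it to $d$ such neighbors. Stop when at least $h$ vertices are full, when there are $M\Delta/d$ centers, or when no new center is available. The centers have total price at most $M$.

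If $h$ vertices are full, take these together with the centers. This set has price at most $M+h$. After deleting $2\ell\Lambda\le h/2$ vertices, at least $h/2$ vertices still have degree at least $h/2$. So the set is rich.

If there are $M\Delta/d$ centers, then there are $M\Delta$ arcs. Select each vertex of $Z$ independently with probability $\ell/\rho^3$, and keep the arcs that enter selected vertices. The expected number of kept arcs is $M\Delta\ell/\rho^3=\ell^2\Lambda^4$. A center has at most $\ell/\rho$ kept outgoing arcs in expectation. The selected vertices have expected price at most $\ell\rho$.

By the Chernoff and Markov inequalities, with probability at least $1/2$ we keep at least $\ell^2\Lambda^4/2$ arcs, each vertex is incident with at most $2h$ of them, and the selected vertices have price at most $10\ell\rho$. Deleting $2\ell\Lambda$ vertices then destroys at most $4\ell^2\Lambda^3$ kept arcs. So the centers and the selected vertices form a rich set of price $O(M)$.

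We may thus assume that every run ends with fewer than $h$ full vertices and fewer than $M\Delta/d$ centers. Delete the full vertices of all runs and the centers of the run with $d=\Delta$. This removes at most $Lh+M$ vertices. Call the rest $Z'$. A vertex of $Z'$ with price at most $d/\Delta$ and degree at least $d$ in $G[Z']$ was a center in run $d$. As all prices in $Z$ are at most $1$, the graph $G[Z']$ has maximum degree less than $\Delta$.

We now check (R2). A vertex $v$ with degree in $[d,2d)$ in $G[Z']$ either was a center in run $d$ or has degree less than $2\Delta p(v)$. Summing degrees gives
\[
e(A)\le\Delta p(A)+M\Delta L\qquad\text{for all }A\subseteq Z'.
\]
A complete family of $M$ sets of price at most $1$ would therefore give $\binom M2\le M\Delta(1+L)$. This is impossible, since $M>\Delta\Lambda^4$.

\emph{Step 2: sparsifying neighborhoods.} Put $q=q_\ell$. For $v\in Z'$, let $S_v=N(v)\cap Z'$, and let $T_v$ be the set of vertices of $Z'$ with at least $4q$ neighbors in $S_v$. Let $T'_v$ consist of $\min\{\Delta,|T_v|\}$ vertices of $T_v$.

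While some $G[S_v\cup T'_v]$ has a subgraph of minimum degree at least $q$, apply Lemma~\ref{lem:trim} to that subgraph. Delete the vertices of the resulting graph $H$ from $Z'$, and recompute the sets. Each step deletes at most $2\Delta\le M$ vertices.

If the number of vertices deleted in this way reaches $M$, stop. These vertices have price at most $2M$. They carry a subgraph of maximum degree at most $5q$ with at least $Mq/(24L)$ edges. Removing $2\ell\Lambda$ vertices leaves at least $(M/(24L)-10\ell\Lambda)q\ge\ell\rho q=\ell^2\Lambda$ edges, so they form a rich set.

Otherwise, at the end every nonempty $A\subseteq S_v\cup T'_v$ has $e(A)<q|A|$. If $|T'_v|=\Delta$, then $S_v\cup T'_v$ would span at least $2q\Delta$ edges on at most $2\Delta$ vertices. Hence $T'_v=T_v$. For $S\subseteq S_v$ and $T\subseteq Z'$, we get
\[
e(S,T)=e(S,T\setminus T_v)+e(S,T\cap T_v)\le4q|T|+2q(|S|+|T|).
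\]
This proves (R1). So $Z'$ is a region, and we deleted $O(M)$ vertices in total.
\end{proof}

\subsection{Building Blocks and Regions: Proof of Lemma~\ref{lem:refine}}\label{sec:refine}

\paragraph{Description of the Algorithm.}
First kill the vertices of the given items. The algorithm then proceeds in \emph{phases}. A phase has a parameter $m$, which is a power of $\Lambda$. It starts with a family $\cP$ of $P'$ disjoint items with at most $mP'$ non-adjacent pairs, where $P/L^{O(1)}\le P'\le P$. The first phase has $m=P$ and uses the given items. Each later phase divides $m$ by $\Lambda$, so there are $O(1)$ phases.

A phase begins by discarding the items that are non-adjacent to at least $4m$ others. At least $P'/2$ items remain. Each is non-adjacent to at most $4m$ items, counting itself.

If $m\le\Lambda^2$, greedily choose at least $P'/(8m)\ge P/\Lambda^4$ pairwise adjacent items. Make each a block of level $1$, and return outcome (i). This covers the case $P=1$.

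Otherwise, put $\ell=m/\Lambda^3$ and $\delta=L^{-9}$. Repeat the following step until $\cP$ is empty. Set $\cQ=\cP$. While $|\cQ|\ge m/\Lambda$ and some item of $\cQ$ is adjacent to at least $\delta|\cQ|$ items of $\cQ$, \emph{select} that item, and remove it and all items adjacent to it from $\cQ$. At most $L^{10}$ items are selected, and their union is independent. There are two cases.

\medskip\noindent\textbf{Case 1: $|\cQ|<m/\Lambda$.} If no item was selected, select any one. Remove the selected items from $\cP$ and call their union a \emph{seed}. The seed is non-adjacent to fewer than $m/\Lambda$ of the items left in $\cP$.

\medskip\noindent\textbf{Case 2: $|\cQ|\ge m/\Lambda$.} The selected items stay in $\cP$. Each item of $\cQ$ is adjacent to fewer than $\delta|\cQ|$ items of $\cQ$, and so $|\cQ|\le5m$. Apply Lemma~\ref{lem:test} at level $\ell$ to
\[
Z=\{v\text{ live}:\ v\text{ has a neighbor in at most }|\cQ|/L^2\text{ items of }\cQ\}.
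\]

For outcomes (b) and (c), we will form $\ell$ sets one after another. Each is the union of at most $L^4$ independent uniform samples from $\cQ$. Such a union fails to be independent with probability at most $L^8\delta=o(1)$. It meets an earlier union with probability at most $\ell L^8/|\cQ|=o(1)$. Hence we can make the $\ell$ unions independent and disjoint, and also give each any further checkable property that holds with probability $1-o(1)$.

\begin{itemize}
\item[(a)] \emph{We get a dense spot $W$.} As $|W|\le5m/\Lambda^2\le|\cQ|$, we can choose a uniformly random injection from $W$ to $\cQ$. Add each vertex of $W$ to its item if it has no neighbor there. Consider an edge of $G[W]$. With probability at least $1-2/L^2-2\delta$, both endpoints are added and their items were non-adjacent before. Different edges give different pairs of items. So, by Markov's inequality, with probability $1-o(1)$ we create at least $\ell^2/4$ new adjacent pairs.

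Kill $W$. Discard from $\cP$ every item that has received $\Lambda^5$ vertices during this phase.

\item[(b)] \emph{We get a reserve $W$.} Let $\cQ^+$ consist of the items of $\cP$ that are adjacent to fewer than half of the items of $\cQ$. Then $\cQ\subseteq\cQ^+$, and counting non-adjacent pairs gives $|\cQ^+|\le8m$.

A union of $2L$ samples is adjacent to all items of $\cP\setminus\cQ^+$, except with probability $n2^{-2L}$. Since $W\subseteq Z$, it touches a given edge of $G[W]$ with probability at most $4/L$. So with probability $1-o(1)$, it touches at most $e(W)/20$ edges. Take $\ell$ unions with these two properties as the cores of a block with reserve $W$.

Add the charge of this block to the prices, and kill the vertices whose price now exceeds $1$. Remove $\cQ^+$ from $\cP$.

\item[(c)] \emph{We get a region $Z\setminus X$.} A union of $L^4$ samples dominates all live vertices outside $Z$, except with probability $n(1-L^{-2})^{L^4}=o(1)$. Record $\ell$ such unions together with the region. Kill $X$, and remove $\cQ$ from $\cP$. The live non-neighbors of each recorded union now lie in the region.
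\end{itemize}

\paragraph{Ending a Phase.}
Outcome (a) occurs at most $4mP'/\ell^2$ times. So it kills at most $20P'\Lambda^4$ vertices and discards at most $20P'/\Lambda$ items. Therefore at least $P'/3$ items leave $\cP$ through (b), (c) or Case~1. One of these three accounts for at least $P'/9$ items.

If (b) does, the blocks of this phase have total level at least $\ell P'/(72m)\ge P/\Lambda^4$. We append them to $\cS$ in order of creation, and return outcome (i).

Otherwise, if (c) does, we recorded at least $\ell P'/(45m)\ge P/\Lambda^4$ unions in this phase. We return $P/\Lambda^4$ of them and the regions of this phase as outcome (ii).

In the remaining case, there are at least $P'/(9L^{10})$ seeds. Later seeds are disjoint unions of items that were still in $\cP$, possibly enlarged. So each seed is non-adjacent to fewer than $m/\Lambda$ later seeds. We start a new phase on the seeds with parameter $m/\Lambda$. We keep the current state, and forget the blocks and regions of the finished phase.

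\begin{proof}[Proof of Lemma~\ref{lem:refine}]
We verify the remaining claims about this algorithm.

\emph{Sizes.} Every set formed is independent, lies in the original set $U$, and contains a given item. A phase adds at most $\Lambda^5$ vertices to an item and takes unions of at most $L^{10}$ items. So all sizes are at most $sL^{O(1)}\le B$.

\emph{Cost.} Each occurrence of (b) or (c) removes at least $\ell$ items from $\cP$. Hence the blocks and regions of one phase have total level at most $P$. An occurrence of (b) adds $40\ell B$ to the total price. It kills at most $41\ell B$ vertices, since the new price of $W$ is at most $41\ell B$. An occurrence of (c) kills at most $\ell B$ vertices. The given items and the dense spots contain $O(PB)$ vertices. So the cost grows by $O(PB)=O(K/\Lambda)$. In particular, the total price stays below $K\le\rho^4$. Also $\ell\le P\le\rho^3$, so Lemma~\ref{lem:test} was always applicable.

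\emph{Outcome (i) is a system.} New cores lie in $U$ and contain given items, so they are disjoint from, and adjacent to, the old cores. A core created in (b) is adjacent to every item left in $\cP$, and hence to all cores of later blocks of that phase. This gives (S1).

The prices always dominate the sum of the charges of the blocks created so far. Each reserve of level $\ell$ has price at most $\ell B$ when chosen, which gives (S2). A vertex of a new core had price at most $1$ when it was killed, and all later reserves avoid it. New reserves also avoid the old cores. This gives (S3), and shows that the final state supports the extended system.
\end{proof}

\subsection{Distributing the Reserves: Proof of Lemma~\ref{lem:harvest}}\label{sec:harvest}

We first treat a single block that has kept half of the edges of its reserve.

\begin{lemma}\label{lem:block}
Consider a block of level $\ell$ with reserve $W\neq\emptyset$. Let $W'\subseteq W$ be disjoint from its cores, with $e(W')\ge e(W)/2$. We can extend at least $\ell/2$ of the cores by vertices of $W'$ so that they form a complete family.
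\end{lemma}

\begin{proof}
Put $m=e(W)$, $d=\ell L^2$ and $\theta=1/(10\sqrt m)$. Then $\theta d\le L^2/\Lambda^{1/4}$. Start with the cores as classes and perform $L^2$ rounds. In a round, each vertex of $W'$ that has not yet proposed acts independently. It proposes to at most one class, choosing each class with probability $\theta$. It joins that class if it has no neighbor in the class and no neighbor proposing to the class in this round. The classes stay independent and disjoint.

An edge of $G[W']$ is \emph{closed} for a class if one of its endpoints has already proposed or has a neighbor in the class. A class is \emph{good} as long as at most $m/10$ edges are closed for it. Initially at most $m/20$ edges are closed for each class. In one round, a given edge becomes closed for a given class with probability at most $2\theta(\ell+d)$. Since $L^2\theta d=o(1)$, Markov's inequality shows that each class stays good with probability $1-o(1)$. So with probability $1-o(1)$, at least half of the classes stay good.

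Suppose classes $i\ne j$ are good at the start of a round. At least $3m/10$ edges are closed for neither. Orient these edges arbitrarily. For such an edge $uv$, let $A_{uv}$ be the event that $u$ joins $i$ and $v$ joins $j$ in this round. Then $\Pr[A_{uv}]\ge\theta^2(1-2\theta d)$. Two such events both occur with probability at most $\theta^4$ if their edges are disjoint, and at most $\theta^3$ otherwise. By inclusion--exclusion, some event occurs with probability at least
\[
\tfrac3{10}m\theta^2(1-2\theta d)-\tfrac12m^2\theta^4-md\theta^3\ge\tfrac1{500}.
\]
Thus two given classes end up good and non-adjacent with probability at most $(1-1/500)^{L^2}$. A union bound over the pairs of classes finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:harvest}]
Obtain $W'_t$ from $W_t$ by deleting the vertices of all cores and of all later reserves. The sets $W'_t$ are pairwise disjoint. Let $\alpha_t$ be the fraction of the edges of $G[W_t]$ that are lost, with $\alpha_t=0$ if $W_t=\emptyset$. By the definition of the charge, $20\ell_tB\alpha_t\le\pi_t(W_t\setminus W'_t)$.

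There are $\lambda$ cores, each of size at most $B$. So (S2) and (S3) give
\[
20B\sum_t\ell_t\alpha_t\ \le\ \sum_s\sum_{t<s}\pi_t(W_s)+\sum_{v\text{ in a core}}\ \sum_t\pi_t(v)\ \le\ 2\lambda B .
\]
Hence the blocks with $\alpha_t\le1/2$ have total level at least $4\lambda/5$. Apply Lemma~\ref{lem:block} to those that have a reserve, and keep the single core of each of the others. Sets from different blocks are adjacent by (S1). We obtain a complete family of at least $2\lambda/5$ sets.
\end{proof}

\section{Matching Lower Bound for Achromatic Number}

In this section we prove Theorem~\ref{thm:hard}. Let $\Phi$ be a \textsc{3-Sat} formula with $\nu$ variables and clauses $C_1,\dots,C_s$, where $s\ge2$. Fix a large constant $d$, and put $h=(s+\nu+d)^d$. We place a copy of the literals of $\Phi$ on every line of a triangle-free configuration. The configuration is the classical one of Behrend~\cite{Beh} and Ruzsa and Szemer\'edi~\cite{RS}.

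\paragraph{Points and Lines.}
By the pigeonhole principle, some set $A\subseteq[h]^d$ of at least $h^{d-2}/d\ge h^{d-3}$ vectors lies on a sphere centered at the origin. The \emph{points} are the elements of $[s]\times[(s+1)h]^d$, and the first coordinate of a point is its \emph{index}. For $x\in[h]^d$ and $a\in A$, there is a \emph{line} $\{(c,x+ca):c\in[s]\}$ with direction $a$. The numbers $T$ of points and $K$ of lines satisfy
\[
T\le h^{d+2},\qquad h^{2d-3}\le K\le h^{2d}.
\]

\begin{observation}\label{obs:lines}
Two distinct lines share at most one point. Every nonempty family of pairwise intersecting lines has a common point.
\end{observation}

\begin{proof}
Two points of a line determine $a$ and $x$. If the second statement fails, some three lines meet pairwise in three distinct points, with indices $c_1<c_2<c_3$. Their directions, suitably named, satisfy $(c_3-c_1)a=(c_2-c_1)a'+(c_3-c_2)a''$. By strict convexity of the Euclidean ball, $a=a'=a''$. Intersecting lines with the same direction coincide, a contradiction.
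\end{proof}

\paragraph{The Graph.}
The graph $G$ has a vertex $(e,\alpha)$ for every line $e$ and literal $\alpha$. Two vertices on the same line are adjacent exactly when their literals are complementary. For distinct lines $e,f$, the vertices $(e,\alpha)$ and $(f,\beta)$ are \emph{non-adjacent} exactly when $e$ and $f$ share a point, of index $c$ say, and neither $\alpha$ nor $\beta$ occurs in $C_c$. The graph has $n=2\nu K\le hK\le h^{2d+1}$ vertices and can be built in polynomial time.

\begin{lemma}\label{lem:gap}
If $\Phi$ is satisfiable, then $\psi(G)\ge K$. Otherwise, $\psi(G)\le T+\sqrt{Tn}$.
\end{lemma}

\begin{proof}
Given a satisfying assignment, take for each line $e$ the independent set $\{(e,\alpha):\alpha\text{ is true}\}$. The sets of two disjoint lines are adjacent. If $e$ and $f$ meet in a point of index $c$, then $(e,\alpha)$ and $(f,\alpha)$ are adjacent for a true literal $\alpha$ of $C_c$. So these $K$ sets form a complete family.

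Now let $\Phi$ be unsatisfiable. For a point $z$ of index $c$, put $A_z=\{(e,\alpha):z\in e,\ \alpha\notin C_c\}$. We claim that every nonempty independent set $I$ lies in some $A_z$.

If $I$ uses one line, its literals extend to an assignment. This assignment falsifies some clause $C_c$, and we take for $z$ the point of index $c$ on that line. If $I$ uses several lines, they pairwise intersect. By Observation~\ref{obs:lines}, they have a common point $z$, which is the only common point of any two of them. Every vertex of $I$ has a non-neighbor in $I$ on another line, and so belongs to $A_z$. This proves the claim.

Assign each class of a complete coloring to a point $z$ whose set $A_z$ contains it. Let $m_z$ be the number of classes assigned to $z$. Every edge inside $A_z$ joins complementary literals on one line. The whole graph has $n/2$ such edges, and each joins one pair of classes. Hence $\sum_z\binom{m_z}2\le n/2$, and so $\sum_{z:m_z\ge1}(m_z-1)^2\le n$. The Cauchy--Schwarz inequality gives $\sum_zm_z\le T+\sqrt{Tn}$.
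\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For $d>6$ we have $T\le n$. The ratio between the two bounds in Lemma~\ref{lem:gap} is then at least
\[
\frac{K}{2\sqrt{Tn}}\ \ge\ \frac12\sqrt{\frac{K}{hT}}\ \ge\ \frac12\,h^{(d-6)/2}\ \ge\ \frac12\,n^{(d-6)/(4d+2)} .
\]
This exceeds $n^{1/4-\varepsilon}$ when $d$ is sufficiently large. So an $n^{1/4-\varepsilon}$-approximation would decide whether $\Phi$ is satisfiable.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ALPSV} A. Agrawal, D. Lokshtanov, F. Panolan, S. Saurabh and S. Verma. Parameterized saga of first-fit and last-fit coloring. In \emph{STACS}, 2025. arXiv:2410.20629.
\bibitem{BY} E. Balas and C. S. Yu. On graphs with polynomially solvable maximum-weight clique problem. \emph{Networks} 19, 1989.
\bibitem{Beh} F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA} 32, 1946.
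\bibitem{BD} C. Berge and P. Duchet. A generalization of Gilmore's theorem. In \emph{Recent Advances in Graph Theory}, Academia, Prague, 1975.
\bibitem{Bod} H. L. Bodlaender. Achromatic number is NP-complete for cographs and interval graphs. \emph{Inform. Process. Lett.} 31, 1989.
\bibitem{CE} N. Cairnie and K. Edwards. Some results on the achromatic number. \emph{J. Graph Theory} 26, 1997.
\bibitem{CV} A. Chaudhary and S. Vishwanathan. Approximation algorithms for the achromatic number. \emph{J. Algorithms} 41, 2001. Preliminary version in \emph{SODA}, 1997.
\bibitem{FHHM} M. Farber, G. Hahn, P. Hell and D. Miller. Concerning the achromatic number of graphs. \emph{J. Combin. Theory Ser. B} 40, 1986.
\bibitem{FKP} U. Feige, G. Kortsarz and D. Peleg. The dense $k$-subgraph problem. \emph{Algorithmica} 29, 2001.
\bibitem{FKMSZ} J. Feigenbaum, S. Kannan, A. McGregor, S. Suri and J. Zhang. On graph problems in a semi-streaming model. \emph{Theoret. Comput. Sci.} 348, 2005.
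\bibitem{HKRS} M. M. Halld\'orsson, G. Kortsarz, J. Radhakrishnan and S. Sivasubramanian. Complete partitions of graphs. \emph{Combinatorica} 27, 2007.
\bibitem{HHP} F. Harary, S. Hedetniemi and G. Prins. An interpolation theorem for graphical homomorphisms. \emph{Portugal. Math.} 26, 1967.
\bibitem{JSSU} S. Jana, S. Saha, S. Saurabh and A. Upasana. Parameterized reunion with achromatic number. In \emph{ISAAC}, 2025.
\bibitem{KW} D. J. Kleitman and K. J. Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.} 41, 1982.
\bibitem{KK} G. Kortsarz and R. Krauthgamer. On approximating the achromatic number. \emph{SIAM J. Discrete Math.} 14, 2001.
\bibitem{KS} G. Kortsarz and S. Shende. Approximating the achromatic number problem on bipartite graphs. In \emph{ESA}, 2003. The algorithm also appears in \emph{SIAM J. Discrete Math.} 21, 2007.
\bibitem{KL} P. Krysta and K. Lory\'s. Efficient approximation algorithms for the achromatic number. In \emph{ESA}, 1999.
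\bibitem{Pyb} L. Pyber. Regular subgraphs of dense graphs. \emph{Combinatorica} 5, 1985.
\bibitem{RS} I. Z. Ruzsa and E. Szemer\'edi. Triple systems with no six points carrying three triangles. In \emph{Combinatorics (Keszthely, 1976)}, North-Holland, 1978.
\bibitem{TIAS} S. Tsukiyama, M. Ide, H. Ariyoshi and I. Shirakawa. A new algorithm for generating all the maximal independent sets. \emph{SIAM J. Comput.} 6, 1977.
\bibitem{YG} M. Yannakakis and F. Gavril. Edge dominating sets in graphs. \emph{SIAM J. Appl. Math.} 38, 1980.
\end{thebibliography}

\end{document}
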